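\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{introtheorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Spc}{\mathcal{S}\mathrm{pc}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Pro}{\mathrm{Pro}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\gl}{\mathrm{gl}_1}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bU}{\mathbf{U}}
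\newcommand{\DD}{\mathbb{D}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}

\title{Monadic resolutions for periodic homology theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Bousfield--Kan completion of a simply connected space at a periodic ring spectrum of height $n$, such as $E(n)$, in all degrees $\ge n+6$. It is the limit of the $E(n)$-localized Taylor tower of the identity. We deduce that the unstable Adams--Novikov spectral sequence of Bendersky and Thompson converges in these stems for every sphere, at every prime and every height, and we identify its abutment. The proof builds on the treatment of monadic resolutions as pro-objects by Bachmann, Engelmann and Mattis.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Every structured ring spectrum $E$ provides a way of resolving a space by infinite loop spaces, and with it an unstable Adams spectral sequence. For $E=H\mathbb F_p$ or $E=BP$ and a simply connected space, this spectral sequence converges to the $p$-completed or $p$-local homotopy groups \cite{BK,BCM}. To study periodic families one would like to take for $E$ a periodic theory, such as the Johnson--Wilson spectrum $E(n)$. Connectivity arguments are then no longer available, and two basic questions remain: \emph{does the spectral sequence converge}, and \emph{what does it compute?} Bendersky and Thompson, who constructed it in this generality, answered both questions at height one.

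\begin{theorem*}[Bendersky--Thompson \cite{BT}]
Let $p$ be odd and $E=E(1)$. The spectral sequence of an odd sphere converges, and the map from the sphere to its $E$-completion is an isomorphism on $v_1$-periodic homotopy groups.
\end{theorem*}

Their proof is a calculation of the $E_2$-term. Further results at height one are due to Bendersky--Davis \cite{BD} and Bousfield \cite{Bou03}, and the $K$-theory localization of an odd sphere had been found by Mahowald--Thompson \cite{MT}. At heights $n\ge2$ the $E_2$-term has been studied \cite{Tho}, and Behrens--Rezk \cite{BR} have computed $K(n)$-local periodic homotopy of spheres from a different resolution, that of the cochain algebra. To our knowledge, convergence and the abutment have remained open for $n \ge 2$, even for spheres.

In this article we answer both questions for all spheres, primes and heights, outside of a range of low stems which depends only on $n$.

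\subsection{Digression: the completion tower}
Let $E$ be an $\mathbb E_1$-ring. The adjunction between pointed spaces and $E$-modules has the monad $\bE(X)=\Omega^\infty(E\wedge X)$. We put
\[ T^sX=\Tot^s\,\bE^{\bullet+1}X, \qquad T^\bullet X=\{T^sX\}_s\in\Pro(\Spc_*), \qquad X^\wedge_E=\lim_s T^sX. \]
The spectral sequence above is that of the tower $T^\bullet X$.

Suppose that $E$ has the Bousfield class of $E(n)$. The tower does not change if we cone off $E$-acyclic spaces in $X$. Write $X\to\Lambda X$ for the result of nullifying the suspensions of all $n$-connected, $E$-acyclic spaces with $p$-torsion homology (Construction~\ref{cons:Lambda}). This is an $E$-homology equivalence, and there is a natural map $\Lambda X\to T^\bullet X$.

Call a map of pro-spaces a \emph{$d$-equivalence} if it induces a pro-isomorphism on the graded group $\bigoplus_{j\ge d}\pi_j$. Throughout the article we put
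\[ N=n+6. \]
We say that $X$ is \emph{convergent} if $\Lambda X\to T^\bullet X$ is an $N$-equivalence.

\subsection{Results}
Fix a prime $p$ and a height $n\ge1$. The ring $E$ may be $E(n)$, Morava $E$-theory (with the ordinary smash product), $v_n^{-1}BP$, $L_n\Sph$, or any other ring which is \emph{admissible} in the sense of Section~\ref{sec:setup}.

\subsubsection{Infinite loop spaces}
\begin{introtheorem}[Theorem~\ref{thm:loop}, Proposition~\ref{prop:LE}]\label{intro:loop}
Let $Y$ be a connective $p$-local spectrum. Then $\Omega^\infty Y$ is convergent, and
\[ \pi_j(\Omega^\infty Y)^\wedge_E\cong\pi_jL_nY\qquad\text{for } j\ge N. \]
If $Y$ is connected, the same formula holds for the $E$-homology localization of $\Omega^\infty Y$.
\end{introtheorem}

The statement on localizations is due to Bousfield for $n=1$ \cite{Bou82}. For its telescopic analogs and related results see \cite{Bou01,Kuh06,BHS}.

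\subsubsection{Simply connected spaces}
Write $P_mX$ for the Taylor approximations of the identity functor, and $\Omega^\infty\DD_mX$ for the layers. Write $\Phi_i$ for the Bousfield--Kuhn functor of height $i$.

\begin{introtheorem}[Theorems~\ref{thm:main} and~\ref{thm:Phi}]\label{intro:main}
Let $X$ be a simply connected $p$-local pointed space. There is a natural zigzag of $N$-equivalences between $T^\bullet X$ and the tower $\{\Lambda P_mX\}_m$, whose $m$-th layer is $N$-equivalent to $\Omega^\infty L_n\DD_mX$. In particular, the groups $\pi_jX^\wedge_E$ for $j\ge N$ do not depend on the choice of $E$, and
\[ \Phi_n(X^\wedge_E)\simeq\lim_m L_{K(n)}\Phi_nP_mX. \]
\end{introtheorem}

\subsubsection{Spheres}
\begin{introtheorem}[Theorem~\ref{thm:spheres}]\label{intro:spheres}
For every $k\ge2$ the $p$-local sphere $S^k$ is convergent. Its completion is $N$-equivalent to the top of a finite tower whose layers are $N$-equivalent to $\Omega^\infty L_n\DD_wS^k$, with $w$ as follows.
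\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l}
Sphere & Layers\\ \hline
$k$ odd & $w=p^a$, $\;0\le a\le n$\\
$k$ even & $w=p^a$ or $2p^a$, $\;0\le a\le n$
\end{tabular}
\end{center}
For $1\le i\le n$, the completion map induces an equivalence $L_{K(i)}\Phi_iS^k\simeq\Phi_i\big((S^k)^\wedge_E\big)$.
\end{introtheorem}

\begin{remark}
We make no claim about stems below $N$, and we have not tried to optimize this constant. We also do not identify the homology localization $L_ES^k$. The factorization $\Lambda S^k\to L_ES^k\to(S^k)^\wedge_E$ only shows that $\pi_j(S^k)^\wedge_E$ is a summand of $\pi_jL_ES^k$ for $j\ge N$.
\end{remark}

\subsection{Application: unstable Adams--Novikov spectral sequences}
Our definition of convergence is uniform in the stem, so it has the following consequence.

\begin{introtheorem}[Corollary~\ref{cor:ss}]
Let $X$ be a $p$-local sphere of dimension $\ge 2$, or the infinite loop space of a connective $p$-local spectrum. In stems $t-s\ge N$, the spectral sequence
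\[ E_2^{s,t}=H^s\big(\pi_t\bE^{\bullet+1}X\big)\Longrightarrow\pi_{t-s}\Lambda X \]
converges strongly, and its $E_\infty$-term has a horizontal vanishing line.
\end{introtheorem}

For $n\ge2$, the $K(n)$-localization in Theorem~\ref{intro:spheres} cannot be omitted (Remark~\ref{rmk:telescope}). So the most literal extension of the Bendersky--Thompson theorem is false.

\subsection{Ingredients of the proof}
Our plan is taken from Bachmann--Engelmann--Mattis \cite{BEM}. They study the monadic tower as a pro-object, compare towers by means of a double resolution that splits in both directions, and use a principal fibration lemma to reduce convergence to infinite loop spaces. Their fibration lemma needs a connective theory, and their induction runs over the Postnikov tower, which is invisible to periodic homotopy. We keep the first two steps and make two replacements.

First, the induction runs over the resolution by $Q=\Omega^\infty\Sigma^\infty$ and over the Taylor tower. The fibration lemma is supplied by Bousfield's theorem on nullifications \cite{Bou94}. The two towers were related by Arone--Kankaanrinta \cite{AK}. We need a comparison that survives periodic localization, and we obtain it from the Bredon cohomology of partition complexes, following an idea of Arone--Dwyer--Lesh \cite{ADL}.

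Second, the case of infinite loop spaces is no longer formal, since $\Omega^\infty Y$ need not come from an $E$-module. We resolve $Y$ by a second monad, built from group rings and spectra of units. Its terms are locally $E(n)$-local in high degrees, by a theorem of Ando--Hopkins--Rezk \cite{AHR}. Its totalization can be computed because the cotangent complex of a group ring remembers the group, as observed by Basterra--Mandell \cite{BM}. Computing a completion from an auxiliary resolution goes back to Bousfield \cite{Bou03}.

\subsection{Organization}
Section~\ref{sec:pro} treats $d$-equivalences and change of resolution. Section~\ref{sec:setup} fixes the axioms on $E$. In Section~\ref{sec:loc} we study $\Lambda$. Section~\ref{sec:BK} contains the main comparison, and Section~\ref{sec:app} the applications. The appendix proves a connectivity estimate for partition complexes.

\subsection{Notation and conventions}
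We work with $\infty$-categories. Spaces are pointed, and $d$-truncated means that $\pi_j=0$ for $j>d$.
\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{l|l|l}
notation & meaning & reference\\ \hline
$L_n$, $L_n^f$ & $E(n)$-localization of spectra, and its finite variant & \cite{Rav}\\
$\Tot^\bullet V$ & the pro-object $\{\Tot^sV\}_s$ & Section~\ref{sec:pro}\\
$A$ & an auxiliary $\mathbb E_\infty$-ring & Section~\ref{sec:setup}\\
$\Lambda$ & nullification at $\Sigma W$ & Construction~\ref{cons:Lambda}\\
$\bU$ & the monad of units & Construction~\ref{cons:U}\\
$K_w$ & partition complex & Section~\ref{subsec:taylor}
\end{tabular}
\end{center}
We use three standard properties of $\Phi_i$ \cite{Kuh08}. It preserves fiber sequences, it inverts $d$-equivalences of spaces, and $\Phi_i\Omega^\infty Y\simeq L_{T(i)}Y$. We also use that $L_n$ is smashing \cite{Rav}, and that $L_{T(i)}L_nY\simeq L_{K(i)}Y$ for $1\le i\le n$.

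\section{Homotopy theory of pro-spaces in high degrees}\label{sec:pro}

For $X\in\Pro(\Spc_*)$ and $d\ge2$ we write $\pi_{\ge d}X$ for the associated pro-object in graded abelian groups. A $d$-equivalence is a map inverted by $\pi_{\ge d}$. We regard spaces as constant pro-objects. The limit in $\Pro(\Spc_*)$ of a cosimplicial space $V^\bullet$ is then $\Tot^\bullet V=\{\Tot^sV\}_s$.

\subsection{Closure properties}
\begin{lemma}\label{lem:closure}
The $d$-equivalences satisfy two-out-of-three and are closed under retracts and limits. A $d$-equivalence between countably indexed pro-spaces induces a $d$-equivalence on their limits in $\Spc_*$.
\end{lemma}
\begin{proof}
Two-out-of-three and retracts are clear. The functor $\pi_{\ge d}$ preserves cofiltered limits by construction. Pullbacks can be computed levelwise, and so give exact sequences
\[ \pi_{\ge d+1}(X\times X')\to\pi_{\ge d+1}B\to\pi_{\ge d}(X\times_BX')\to\pi_{\ge d}(X\times X')\to\pi_{\ge d}B \]
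in the abelian category of graded pro-groups. The five lemma gives closure under pullbacks, and hence under all limits. The last claim follows from the Milnor sequence, since $\lim$ and $\lim^1$ invert pro-isomorphisms.
\end{proof}

\subsection{Exact resolutions}
\begin{lemma}\label{lem:tot}
Let $V^\bullet$ be a cosimplicial space and $j\ge2$. Suppose that $H^a(\pi_{j+a}V^\bullet)=0$ for $1\le a\le s$. If $x\in\pi_j\Tot^{s+1}V$ maps to zero in $\pi_jV^0$, then it maps to zero in $\pi_j\Tot^sV$.
\end{lemma}
\begin{proof}
Let $F_a$ be the fiber of $\Tot^aV\to\Tot^{a-1}V$. The group $\pi_jF_a$ consists of the normalized $a$-cochains of $\pi_{j+a}V^\bullet$, and the composite $\pi_jF_a\to\pi_j\Tot^aV\to\pi_{j-1}F_{a+1}$ is the coboundary up to sign \cite[X.6]{BK}. Suppose that $x$ vanishes in $\Tot^{a-1}V$, where $1\le a\le s$. Its image in $\Tot^aV$ comes from some $y\in\pi_jF_a$. This image lifts to $\Tot^{a+1}V$, so $y$ is a cocycle. Hence $y$ is a coboundary, and so it maps to zero in $\pi_j\Tot^aV$. We conclude by induction.
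\end{proof}

\begin{definition}
An augmented cosimplicial space $Z\to V^\bullet$ is \emph{exact} if the cochain complex $0\to\pi_jZ\to\pi_jV^0\to\pi_jV^1\to\cdots$ is exact for all $j\ge2$.
\end{definition}

\begin{corollary}\label{cor:exact}
If $Z\to V^\bullet$ is exact, then $Z\to\Tot^\bullet V$ is a $2$-equivalence.
\end{corollary}
\begin{proof}
The map $\pi_jZ\to\pi_j\Tot^sV$ is injective. An element of $\pi_j\Tot^{s+1}V$ restricts to a cocycle in $\pi_jV^0$, which comes from $\pi_jZ$. By Lemma~\ref{lem:tot}, its image in $\pi_j\Tot^sV$ comes from $\pi_jZ$ as well.
\end{proof}

Split cosimplicial objects are exact, and every functor preserves them. For any adjunction $L\dashv R$, both $L(RL)^{\bullet+1}$ and $(RL)^{\bullet+1}R$ are split \cite[Appendix~A]{BEM}.

\subsection{Change of resolution}
The next lemma is the double resolution argument which \cite{BEM} uses to treat products.

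\begin{lemma}\label{lem:change}
Let $Z\to V^\bullet$ be an augmented cosimplicial space such that $\bE^aZ\to\bE^aV^\bullet$ is exact for all $a\ge1$. Then
\[ T^\bullet Z\to\lim_{[k]\in\Delta}T^\bullet V^k \]
is a $2$-equivalence.
\end{lemma}
\begin{proof}
After interchanging limits, the map is the limit over $[a]\in\Delta$ of the maps $\bE^{a+1}Z\to\Tot^\bullet\bE^{a+1}V$. Apply Corollary~\ref{cor:exact} and Lemma~\ref{lem:closure}.
\end{proof}

\section{Setup for the rest of the article}\label{sec:setup}

We fix an $L_n$-local $\mathbb E_1$-ring $E$ and an $L_n$-local $\mathbb E_\infty$-ring $A$ satisfying the following axioms.
\begin{itemize}
\item[(R)] The map of spectra $E\to E\wedge A$ has a retraction.
\item[(F)] For every $A$-module $M$, the map $\pi_*M\to\pi_*(E\wedge M)$ is injective.
\item[(D)] The spectrum $L_n\Sph$ lies in the thick subcategory generated by the spectra $A\wedge M$, for $M\in\Sp$.
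\end{itemize}
We call $E$ \emph{admissible} if such an $A$ exists.

\begin{proposition}
The following rings are admissible.
\begin{enumerate}
\item Any $L_n$-local $\mathbb E_\infty$-ring that satisfies (D), for example $L_n\Sph$.
\item Any $p$-local Landweber exact $\mathbb E_1$-ring $E$ in which $v_n$ is a unit and $E_*/(p,\dots,v_{n-1})\ne0$. Examples are $E(n)$, $v_n^{-1}BP$ and Morava $E$-theory.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1) take $A=E$. For (2) take $A=MU_{(p)}[v_n^{-1}]$. Both $A$ and $E$ are ring spectra with the Bousfield class of $E(n)$, so they are $L_n$-local. The orientation extends to a unital map $A\to E$, and the composite $E\wedge A\to E\wedge E\to E$ proves (R).

The map $A_*\to A_*E$ is faithfully flat, because $A_*$ and $E_*$ are Landweber exact of the same height \cite{HSt,Nau}. Hence $\pi_*(E\wedge M)=A_*E\otimes_{A_*}\pi_*M$, and (F) follows.

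By the Hopkins--Ravenel theorem, $L_n\Sph$ lies in the thick subcategory generated by the spectra $E(n)\wedge M$ \cite[Chapter~8]{Rav}, \cite[Theorem~5.3]{HSa}. Since $E(n)$ is a retract of $A\wedge E(n)$, this gives (D).
\end{proof}

\subsection{First consequences}
The spectra $E$, $A$ and $L_n\Sph$ have the same acyclics. Indeed, $E$-acyclic implies $A$-acyclic by (F), $A$-acyclic implies $L_n\Sph$-acyclic by (D), and $L_n\Sph$-acyclic implies $E$-acyclic because $E\simeq E\wedge L_n\Sph$. From now on we just say \emph{acyclic}.

\begin{lemma}\label{lem:pure}
Let $\Sph\to E'\to E$ be a factorization of the unit with $E'$ finite. For every $A$-module $M$, the map $M\to E'\wedge M$ has a retraction.
\end{lemma}
\begin{proof}
Let $f\colon C\to A$ be the fiber of $A\to E'\wedge A$. The $A$-module $C$ is perfect, so $f$ is a class in $\pi_0$ of its dual $C^\vee$. The image of this class in $\pi_0(E\wedge C^\vee)$ is the composite $C\to A\to E\wedge A$, which is null. By (F), $f$ is null. So $A\to E'\wedge A$ has an $A$-linear retraction, which we tensor with $M$.
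\end{proof}

\section{Homological localization}\label{sec:loc}

\subsection{Units}
The following result is \cite[Theorem~4.11]{AHR}. We recall the proof, since it matters for us that the statement concerns $L_n$ and not only $L_n^f$.

\begin{proposition}[Ando--Hopkins--Rezk]\label{prop:AHR}
Let $B$ be an $L_n$-local $\mathbb E_\infty$-ring. Then the fiber of $\gl B\to L_n\gl B$ is $n$-truncated.
\end{proposition}
\begin{proof}
For an abelian group $G$, the fiber of $HG\to L_nHG=H(G\otimes\mathbb Q)$ is $0$-truncated. So we may replace $\gl B$ by $g=\tau_{\ge1}\gl B$. The space $\Omega^\infty g$ is equivalent to the base component of $\Omega^\infty B$. Applying $\Phi_i$, we see that $L_{T(i)}g\simeq L_{K(i)}B$ for $1\le i\le n$. The telescopic fracture squares now show that $L_n^fg$ is $L_n$-local. Hence $L_n^fg\simeq L_ng$.

Let $C$ be the fiber of $g\to L_n^fg$. Put $F_0=\Sph_{(p)}$, and let $F_{i+1}$ be the cofiber of a $v_i$-self map of $F_i$. For large $j$, the spectrum $\Sigma^jF_{n+1}$ is the suspension spectrum of a connected space, so that
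\[ [\Sigma^jF_{n+1},C]=[\Sigma^jF_{n+1},g]=[\Sigma^jF_{n+1},B]=0. \]
Suppose that $[\Sigma^jF_{i+1},C]=0$ for large $j$, where $0\le i\le n$. Then $v_i$ acts injectively on $[\Sigma^jF_i,C]$ for large $j$. It also acts locally nilpotently, since $C$ is $T(i)$-acyclic. So these groups vanish too. By descending induction, $C$ is bounded above.

Let $\pi_qC$ be the top homotopy group, which is $p$-torsion. If $q>n$, then $K(\pi_qC,q)$ is acyclic \cite{RW}. Its pointed mapping spaces into $\Omega^\infty g$ and $\Omega^\infty L_ng$ are then contractible. So the canonical map $K(\pi_qC,q)\to\Omega^\infty C$ is null, and $\pi_qC=0$.
\end{proof}

\begin{corollary}\label{cor:acyclic}
If $C$ is an $(n+1)$-connective acyclic spectrum, then the space $\Omega^\infty C$ is acyclic.
\end{corollary}
\begin{proof}
The commutative $L_n\Sph$-algebra $L_n\Sph\wedge(\Omega^\infty C)_+$ corepresents $B\mapsto\Map(C,\gl B)$. Since $C$ is acyclic, this is the space of maps from $C$ to the fiber of $\gl B\to L_n\gl B$. By Proposition~\ref{prop:AHR} it is contractible. So the algebra is initial.
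\end{proof}

\subsection{Nullification}
\begin{construction}\label{cons:Lambda}
Let $\mathcal A$ be the class of $n$-connected acyclic spaces whose reduced integral homology is $p$-torsion. Let $W$ be the wedge of a set of representatives of the countable complexes in $\mathcal A$. We write $\Lambda=P_{\Sigma W}$ for the nullification at $\Sigma W$.
\end{construction}

Give a member of $\mathcal A$ a cell structure with trivial $n$-skeleton. The theory $E(n)\vee H\Z[1/p]$ has countable coefficients, so every countable subcomplex lies in a countable subcomplex that belongs to $\mathcal A$. Hence $P_W$ annihilates every member of $\mathcal A$. Note also that $H^{n+1}(W;\Z/p)\ne0$, because $K(\Z/p,n+1)\in\mathcal A$.

The space $\Omega^\infty M$ is $\Sigma W$-null whenever $M$ is $L_n$-local. Therefore $T^\bullet X$ is a tower of $\Sigma W$-null spaces, and $X\to T^\bullet X$ factors uniquely through $\Lambda X$. Every $(n+1)$-truncated space is $\Sigma W$-null as well.

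We use the following results \cite[Theorem~3.1, Section~4 and Theorem~8.1]{Bou94}; see also \cite{Far}. The last one applies because $W$ is $n$-connected, has $p$-torsion homology, and has $H^{n+1}(W;\Z/p)\ne0$.

\begin{theorem}[Bousfield, Farjoun]\label{thm:Bou}
Let $F\to X\to B$ be a fiber sequence of connected spaces.
\begin{enumerate}
\item We have $\Omega\Lambda X\simeq P_W\Omega X$.
\item If $\Lambda F\simeq*$, then $\Lambda X\simeq\Lambda B$. If $B$ is $\Sigma W$-null, then $\Lambda F\to\Lambda X\to B$ is a fiber sequence.
\item The fiber of $\Lambda F\to\fib(\Lambda X\to\Lambda B)$ is an Eilenberg--Mac Lane space $K(G,n+1)$.
\end{enumerate}
\end{theorem}

\begin{proposition}[Fiber lemma]\label{prop:fiber}
\begin{enumerate}
\item For every map $f$ of pointed spaces, $\Lambda\fib(f)\to\fib(\Lambda f)$ is an $(n+3)$-equivalence.
\item For every cosimplicial space $V^\bullet$ and every $s$, the map $\Lambda\Tot^sV\to\Tot^s\Lambda V$ is an $(n+4)$-equivalence.
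\end{enumerate}
\end{proposition}
\begin{proof}
(1) The functor $\Lambda$ acts on each component separately. It commutes with universal covers by Theorem~\ref{thm:Bou}(2). So we may assume that the source and target of $f$ are simply connected, and then Theorem~\ref{thm:Bou}(3) applies.

(2) Consider the map $\Lambda(X\times_BX')\to\Lambda X\times_{\Lambda B}\Lambda X'$ over $\Lambda X'$. Both fibers receive compatible $(n+3)$-equivalences from $\Lambda\fib(X\to B)$, by (1). The five lemma shows that the map is an $(n+4)$-equivalence. Now $\Tot^s$ is the limit of a punctured cube, and hence an iterated pullback. By Lemma~\ref{lem:closure}, the bound does not deteriorate under iteration.
\end{proof}

\begin{proposition}\label{prop:Lambda-loop}
For a $p$-local spectrum $Y$, the map $\Lambda\Omega^\infty Y\to\Omega^\infty L_nY$ is an $(n+4)$-equivalence.
\end{proposition}
\begin{proof}
The fiber $C$ of $Y\to L_nY$ is acyclic and has $p$-torsion homotopy groups. Bounded above torsion spectra are acyclic, so $\tau_{\ge n+2}C$ is acyclic. By Corollary~\ref{cor:acyclic}, the loop space of $\Omega^\infty\tau_{\ge n+2}C$ lies in $\mathcal A$. Thus $\Lambda\Omega^\infty\tau_{\ge n+2}C\simeq*$ by Theorem~\ref{thm:Bou}(1). By part (2) of that theorem, the base component of $\Lambda\Omega^\infty C$ is $(n+1)$-truncated. Now apply Proposition~\ref{prop:fiber}(1) to $\Omega^\infty Y\to\Omega^\infty L_nY$.
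\end{proof}

\section{Bousfield--Kan completion}\label{sec:BK}

We compute $T^\bullet$ in three steps: for $A$-modules, for infinite loop spaces, and for simply connected spaces. Each step is an application of Lemma~\ref{lem:change}, and reduces to the step before.

\subsection{Modules}
\begin{proposition}\label{prop:modules}
If $M$ is an $A$-module, then $\Omega^\infty M\to T^\bullet\Omega^\infty M$ is a $2$-equivalence.
\end{proposition}
\begin{proof}
Put $V^\bullet=\Omega^\infty(E^{\wedge\bullet+1}\wedge M)$. We claim that $\bE^a\Omega^\infty M\to\bE^aV^\bullet$ is exact for every $a\ge0$.

Write $E$ as a filtered colimit of finite spectra $E'$ under $\Sph$. The functor $H=\pi_j\bE^a\Omega^\infty$ preserves filtered colimits. So the cochain complex in question is the filtered colimit of the complexes
\[ 0\to H(M)\to H(E'\wedge M)\to H(E'\wedge E'\wedge M)\to\cdots, \]
whose cofaces insert the unit $\Sph\to E'$. Choose a retraction $r\colon E'\wedge M\to M$ by Lemma~\ref{lem:pure}. The maps $H(\mathrm{id}\wedge r)$ are left inverse to the last coface and commute with the others. Up to sign they form a contracting homotopy. This proves the claim.

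Each $V^k$ comes from an $E$-module, so its monadic resolution is split. Hence all three maps
\[ \Omega^\infty M\to\Tot^\bullet V\to\lim_kT^\bullet V^k\leftarrow T^\bullet\Omega^\infty M \]
are $2$-equivalences, by Corollary~\ref{cor:exact} and Lemmas~\ref{lem:closure} and~\ref{lem:change}. We conclude by two-out-of-three.
\end{proof}

\subsection{Infinite loop spaces}
\begin{construction}\label{cons:U}
The group ring functor $Y\mapsto A[Y]:=A\wedge(\Omega^\infty Y)_+$ takes connective spectra to augmented commutative $A$-algebras. Its right adjoint is
\[ u(B)=\fib(\gl B\to\gl A), \]
which is a direct summand of $\gl B$. We write $\bU(Y)=u(A[Y])$ for the resulting monad on connective spectra.
\end{construction}

If $I$ is the augmentation ideal of $B$, then translation by $1$ identifies $\Omega^\infty u(B)$ with a union of components of $\Omega^\infty I$. In particular, $\Omega^\infty u(B)$ is a pointed retract of $\Omega^\infty I$.

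The next lemma is a case of a result of Basterra--Mandell \cite{BM}.

\begin{lemma}\label{lem:cotangent}
The functor $Y\mapsto A\wedge Y$ on connective spectra factors through $Y\mapsto A[Y]$.
\end{lemma}
\begin{proof}
The trivial square-zero extension functor $M\mapsto A\oplus M$ has a left adjoint $\Theta$. The functor $M\mapsto u(A\oplus M)$ preserves products, and its underlying space is $\Omega^\infty M$. A product-preserving functor from an additive $\infty$-category to spaces lifts uniquely to connective spectra. Hence $u(A\oplus M)\simeq\tau_{\ge0}M$ naturally in $M$. Passing to left adjoints gives $\Theta A[Y]\simeq A\wedge Y$.
\end{proof}

\begin{theorem}\label{thm:loop}
Let $Y$ be a connective $p$-local spectrum. Then both maps
\[ T^\bullet\Omega^\infty Y\longleftarrow\Lambda\Omega^\infty Y\longrightarrow\Omega^\infty L_nY \]
are $(n+4)$-equivalences.
\end{theorem}
\begin{proof}
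Put $V^\bullet=\Omega^\infty\bU^{\bullet+1}Y$, and consider the following zigzag under $\Omega^\infty Y$:
\[ T^\bullet\Omega^\infty Y\xrightarrow{(1)}\lim_kT^\bullet V^k\xleftarrow{(2)}\Tot^\bullet V\xrightarrow{(3)}\Tot^\bullet\Omega^\infty L_n\bU^{\bullet+1}Y\xleftarrow{(4)}\Omega^\infty L_nY. \]
We show that each map is an $(n+2)$-equivalence.

(1) The cosimplicial augmented algebra $A[\bU^{\bullet+1}Y]$ is split. Passing to augmentation ideals, $A\wedge\Omega^\infty Y\to A\wedge V^\bullet$ is split. By (R), the functor $\bE^a$ is a retract of
\[ Z\mapsto\bE^{a-1}\Omega^\infty(E\wedge A\wedge Z) \]
for $a\ge1$, and this functor factors through $Z\mapsto A\wedge Z$. So $\bE^a\Omega^\infty Y\to\bE^aV^\bullet$ is exact, and Lemma~\ref{lem:change} applies.

(2) Each $V^k$ is a retract of the infinite loop space of an $A$-module. Apply Proposition~\ref{prop:modules} and Lemma~\ref{lem:closure}.

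(3) Each $\bU^{k+1}Y$ is a summand of the spectrum of units of an $L_n$-local $\mathbb E_\infty$-ring. By Proposition~\ref{prop:AHR}, the map $V^k\to\Omega^\infty L_n\bU^{k+1}Y$ is an $(n+2)$-equivalence. Apply Lemma~\ref{lem:closure}.

(4) Consider the spectra $M$ for which $M\wedge Y\to\Tot^\bullet(M\wedge\bU^{\bullet+1}Y)$ is an equivalence in $\Pro(\Sp)$. They form a thick subcategory. By Lemma~\ref{lem:cotangent}, $A\wedge Y\to A\wedge\bU^{\bullet+1}Y$ is split, so this subcategory contains all spectra $A\wedge M'$. By (D) it contains $L_n\Sph$. Hence (4) is an equivalence.

All five objects are pro-systems of $\Sigma W$-null spaces, so the zigzag lies under $\Lambda\Omega^\infty Y$. The theorem now follows from Proposition~\ref{prop:Lambda-loop}.
\end{proof}

\subsection{Taylor towers}\label{subsec:taylor}
Let $\Pi_w$ be the lattice of partitions of $\{1,\dots,w\}$. Its least element $\hat0$ is the discrete partition, and its greatest element $\hat1$ has one block. Let $K_w$ be the pointed simplicial $\Sigma_w$-set obtained from the nerve of $\Pi_w$ by collapsing all chains $\lambda_0\le\dots\le\lambda_a$ with $\lambda_0\ne\hat0$ or $\lambda_a\ne\hat1$. We write $K_{w,a}$ for its pointed set of $a$-simplices, and $F(-,-)$ for function spectra.

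We use the following description of the Taylor towers of the iterates of $Q$ \cite{AK}; see also \cite{AM,AC}.

\begin{theorem}[Arone--Kankaanrinta]\label{thm:AK}
Let $X$ be simply connected.
\begin{enumerate}
\item The $w$-th layer of the cosimplicial functor $Q^{\bullet+1}$ at $X$ is the infinite loop space of the cosimplicial spectrum
\[ C_w^\bullet=F(K_{w,\bullet},\Sigma^\infty X^{\wedge w})_{h\Sigma_w}. \]
\item For each $a$, the Taylor tower of $Q^{a+1}$ at $X$ converges, and splits as the product of its layers.
\item The map $P_mX\to\Tot^sP_m(Q^{\bullet+1})(X)$ is an equivalence for $s\ge m$.
\end{enumerate}
\end{theorem}

For the rest of this section, $X$ is simply connected and $p$-local. Put
\[ X_{s,m}=\Tot^sP_m(Q^{\bullet+1})(X),\qquad R_{s,m}=\fib\big(\Tot^sQ^{\bullet+1}X\to X_{s,m}\big). \]
The connectivity of the $R_{s,m}$ says nothing about their periodic homotopy. We need the following stronger statement.

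\begin{proposition}\label{prop:null}
If $s\ge1$ and $m\ge p^s$, then $\Omega^2R_{s+1,m}\to\Omega^2R_{s,m}$ is nullhomotopic.
\end{proposition}
\begin{proof}
Let $R^\bullet$ be the fiber of $Q^{\bullet+1}X\to P_m(Q^{\bullet+1})(X)$, so that $R_{s,m}=\Tot^sR$. Fix a pointed space $Z$ and $t\ge2$. By Theorem~\ref{thm:AK}(1) and (2), the cochain complex $\pi_t\Map_*(Z,R^\bullet)$ is the limit of a tower of surjections starting at zero. The successive kernels are the complexes
\[ [\Sigma^t\Sigma^\infty Z,C_w^\bullet],\qquad w>m. \]
By Corollary~\ref{cor:bredon}, each kernel has no cohomology in degrees $\le s$. The same then holds for every stage of the tower, and for the limit by the Milnor sequence.

Apply Lemma~\ref{lem:tot} to $\Map_*(Z,R^\bullet)$ with $j=2$. Since $H^0$ vanishes as well, the map $[Z,\Omega^2R_{s+1,m}]\to[Z,\Omega^2R_{s,m}]$ is zero. Now take $Z=\Omega^2R_{s+1,m}$.
\end{proof}

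\subsection{The comparison}
\begin{theorem}\label{thm:main}
Let $X$ be simply connected and $p$-local. There is a natural zigzag of $N$-equivalences under $\Lambda X$ between $T^\bullet X$ and $\{\Lambda P_mX\}_m$. Moreover, both maps
\[ \fib(\Lambda P_mX\to\Lambda P_{m-1}X)\longleftarrow\Lambda\Omega^\infty\DD_mX\longrightarrow\Omega^\infty L_n\DD_mX \]
are $(n+4)$-equivalences.
\end{theorem}
\begin{proof}
The last claim follows from Propositions~\ref{prop:fiber}(1) and~\ref{prop:Lambda-loop}. The zigzag is
\begin{multline*}
T^\bullet X\xrightarrow{(1)}\lim_kT^\bullet Q^{k+1}X\xleftarrow{(2)}\Tot^\bullet\Lambda Q^{\bullet+1}X\xleftarrow{(3)}\{\Lambda\Tot^sQ^{\bullet+1}X\}_s\\
\xrightarrow{(4)}\{\Lambda X_{s,m}\}_{s,m}\xleftarrow{(5)}\{\Lambda P_mX\}_m.
\end{multline*}
It lies under $X$ and consists of pro-systems of $\Sigma W$-null spaces. So it lies under $\Lambda X$.

The resolution $\Sigma^\infty X\to\Sigma^\infty Q^{\bullet+1}X$ is split, and $\bE$ factors through $\Sigma^\infty$. Hence (1) is a $2$-equivalence by Lemma~\ref{lem:change}. The map (2) is an $(n+4)$-equivalence by Theorem~\ref{thm:loop} and Lemma~\ref{lem:closure}. The map (3) is one by Proposition~\ref{prop:fiber}(2). The map (5) is an equivalence by Theorem~\ref{thm:AK}(3).

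It remains to treat (4). Proposition~\ref{prop:fiber}(1), applied twice, gives natural isomorphisms $\pi_j\Lambda\Omega^2Z\cong\pi_{j+2}\Lambda Z$ for $j\ge n+3$. The functor $\Lambda$ preserves nullhomotopic maps. So Proposition~\ref{prop:null} shows that $\pi_{\ge n+5}\{\Lambda R_{s,m}\}_{s,m}$ is pro-zero. By Proposition~\ref{prop:fiber}(1), the same holds for the fiber of (4). The long exact sequence shows that (4) is an $(n+6)$-equivalence.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Periodic homotopy}
\begin{lemma}\label{lem:Phi}
Let $X$ be simply connected and $p$-local, and let $1\le i\le n$. Then $\Phi_iP_mX\to\Phi_i\Lambda P_mX$ is a $K(i)$-localization.
\end{lemma}
\begin{proof}
By the last part of Theorem~\ref{thm:main}, the induced map on $m$-th layers is
\[ L_{T(i)}\DD_mX\to L_{T(i)}L_n\DD_mX\simeq L_{K(i)}\DD_mX. \]
The claim follows by induction on $m$.
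\end{proof}

\begin{theorem}\label{thm:Phi}
For $X$ simply connected and $p$-local, we have $\Phi_n(X^\wedge_E)\simeq\lim_mL_{K(n)}\Phi_nP_mX$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:main} and Lemma~\ref{lem:closure}, $\Phi_n(X^\wedge_E)\simeq\Phi_n\lim_m\Lambda P_mX$. In view of Lemma~\ref{lem:Phi}, it suffices to show that $\Phi_n$ preserves limits of $\Sigma W$-null spaces.

Choose a finite complex $F$ of type $n$ with a $v_n$-self map whose cofiber is the suspension of a member of $\mathcal A$. If $Z$ is $\Sigma W$-null, this self map acts invertibly on the groups $\pi_j\Map_*(F,Z)$ with $j\ge1$. These groups therefore agree with $\pi_jF(\Sigma^\infty F,\Phi_nZ)$. The functor $\Map_*(F,-)$ preserves limits, and the periodic groups $\pi_*F(\Sigma^\infty F,-)$ detect equivalences of $T(n)$-local spectra. The claim follows.
\end{proof}

\subsection{Spheres}
We need two further results. Let $X=S^k_{(p)}$ with $k\ge2$. Put $m_0=p^n$ if $k$ is odd, and $m_0=2p^n$ if $k$ is even.
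\begin{itemize}
\item (Arone--Mahowald \cite[Sections~3 and~4]{AM}.) The spectrum $\DD_wX$ vanishes unless $w$ is a power of $p$, or $k$ is even and $w$ is twice a power of $p$. For $m\ge m_0$, the map $X\to P_mX$ is an isomorphism on rational homotopy groups and on $v_i$-periodic homotopy groups for $1\le i\le n$.
\item (Bousfield \cite[Section~13]{Bou94}, see also \cite{Heu}.) Let $V$ be a finite $p$-local suspension of type $n+1$. There is an integer $d$ with the following property. If a $d$-connected $p$-local space $Z$ has trivial rational homotopy groups and trivial $v_i$-periodic homotopy groups for $1\le i\le n$, then $P_VZ\simeq*$.
\end{itemize}

\begin{theorem}\label{thm:spheres}
Let $X=S^k_{(p)}$ with $k\ge2$. Then both maps
\[ T^\bullet X\longleftarrow\Lambda X\longrightarrow\Lambda P_{m_0}X \]
are $N$-equivalences. For $1\le i\le n$, the map $\Phi_iX\to\Phi_i(X^\wedge_E)$ is a $K(i)$-localization.
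\end{theorem}
\begin{proof}
Choose $V$ to be the suspension of a member of $\mathcal A$, so that $\Lambda V\simeq*$. The connectivity of the fiber $Z_m$ of $X\to P_mX$ tends to infinity with $m$. By the two results above, $P_VZ_m\simeq*$ for large $m$, and hence $\Lambda Z_m\simeq*$. By Theorem~\ref{thm:Bou}(2), $\Lambda X\to\Lambda P_mX$ is an equivalence for large $m$. Theorem~\ref{thm:main} now shows that $\Lambda X\to T^\bullet X$ is an $N$-equivalence.

For $w>m_0$, the spectrum $\DD_wX$ has trivial rational and $v_i$-periodic homotopy for $i\le n$. So $L_n\DD_wX=0$. By Theorem~\ref{thm:main}, the map $\Lambda P_wX\to\Lambda P_{w-1}X$ is then an $(n+5)$-equivalence. This proves the claim about $\Lambda P_{m_0}X$.

Finally, the map $\Phi_iX\to\Phi_i(X^\wedge_E)$ is now identified with $\Phi_iP_{m_0}X\to\Phi_i\Lambda P_{m_0}X$. Apply Lemma~\ref{lem:Phi}.
\end{proof}

Together with the description of the layers in Theorem~\ref{thm:main}, this proves Theorem~\ref{intro:spheres}.

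\begin{corollary}\label{cor:ss}
Let $X$ be convergent, for example a space as in Theorem~\ref{thm:loop} or Theorem~\ref{thm:spheres}. Then $\pi_j\Lambda X\cong\pi_jX^\wedge_E$ for $j\ge N$, and the following hold.
\begin{enumerate}
\item There is an $s_0$ such that $\pi_j\Lambda X\to\pi_jT^{s_0}X$ is injective for all $j\ge N$.
\item For each $s$ there is an $r$ such that, for all $j\ge N$, every class in $\pi_jT^sX$ which lifts to $T^{s+r}X$ comes from $\pi_j\Lambda X$.
\end{enumerate}
Consequently, in stems $\ge N$ the spectral sequence converges strongly to $\pi_*\Lambda X$, and $E_\infty^{s,t}=0$ for $s>s_0$.
\end{corollary}
\begin{proof}
The first claim is Lemma~\ref{lem:closure}. Statements (1) and (2) say that the kernel and the cokernel of $\pi_{\ge N}\Lambda X\to\pi_{\ge N}T^\bullet X$ are pro-zero. By (2), the $E_\infty$-term is the associated graded group of the filtration of $\pi_j\Lambda X$ by the kernels of the maps to $\pi_jT^sX$. By (1), this filtration vanishes beyond $s_0$.
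\end{proof}

\begin{remark}\label{rmk:telescope}
Let $n\ge2$. Then $\Phi_nS^k\to\Phi_n\big((S^k)^\wedge_E\big)$ fails to be an equivalence for infinitely many odd $k$. Indeed, otherwise $\Phi_nS^k$ would be $K(n)$-local for all large odd $k$. For a finite spectrum $F$ of type $n$ we have
\[ \operatorname*{colim}_k\,F\wedge\Sigma^{-k}\Phi_nS^k\simeq F\wedge L_{T(n)}\Sph, \]
and this telescope would be $L_n$-local. This contradicts the disproof of the telescope conjecture \cite{BHLS}.
\end{remark}

\subsection{Localization of infinite loop spaces}
Write $L_E$ for the localization of spaces at $E$-homology. The next result completes the proof of Theorem~\ref{intro:loop}.

\begin{proposition}\label{prop:LE}
If $Y$ is a connected $p$-local spectrum, then $L_E\Omega^\infty Y\to\Omega^\infty L_nY$ is an $(n+4)$-equivalence.
\end{proposition}
\begin{proof}
The functor $L_E$ preserves finite products and connected spaces. So the localization map is $\Omega^\infty$ of a map $Y\to Y'$ of connected $p$-local spectra. It induces an equivalence $A[Y]\to A[Y']$. By Lemma~\ref{lem:cotangent} we get $A\wedge Y\simeq A\wedge Y'$, and hence $L_nY\simeq L_nY'$. The space $\Omega^\infty Y'$ is $E$-local and therefore $\Sigma W$-null. Now apply Proposition~\ref{prop:Lambda-loop} to $Y'$.
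\end{proof}

\appendix
\section{Fixed points in partition complexes}

Arone, Dwyer and Lesh \cite{ADL} computed the Bredon cohomology of $K_w$ for a large class of $p$-local Mackey functors. We need only a vanishing range, and for this the following direct argument suffices.

\begin{lemma}\label{lem:fixed}
Let $H\subset\Sigma_w$ be a $p$-group, and suppose that $w>p^s$ with $s\ge1$. Then $K_w^H$ is $s$-connected.
\end{lemma}
\begin{proof}
The space $K_w^H$ is the double suspension of the nerve of $\Pi_w^H\smallsetminus\{\hat0,\hat1\}$, where $\Pi_w^H$ is the lattice of $H$-invariant partitions. By the crosscut theorem \cite[Theorem~10.8]{Bjo}, this nerve is equivalent to the simplicial complex $\Gamma$ of those sets of coatoms of $\Pi_w^H$ whose meet is not $\hat0$.

The blocks of a coatom form an $H$-set with at least two elements, whose only quotients are itself and the point. If this $H$-set is not transitive, it has two elements. If it is transitive, its stabilizers are maximal subgroups of $H$, so it has $p$ elements. Thus a coatom has at most $p$ blocks.

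The meet of at most $s$ coatoms therefore has at most $p^s<w$ blocks, and is not $\hat0$. So $\Gamma$ contains the $(s-1)$-skeleton of the simplex on the nonempty set of coatoms. Hence $\Gamma$ is $(s-2)$-connected.
\end{proof}

\begin{corollary}\label{cor:bredon}
Let $M$ be a $p$-local spectrum with an action of $\Sigma_w$, and let $Z$ be any spectrum. Suppose that $w>p^s$ with $s\ge1$. Then the cochain complex $[Z,F(K_{w,\bullet},M)_{h\Sigma_w}]$ has no cohomology in degrees $\le s$.
\end{corollary}
\begin{proof}
Let $G\subset\Sigma_w$ be a Sylow $p$-subgroup. Transfer and projection give maps of cosimplicial spectra
\[ F(K_{w,\bullet},M)_{h\Sigma_w}\to F(K_{w,\bullet},M)_{hG}\to F(K_{w,\bullet},M)_{h\Sigma_w}. \]
The composite is induced by smashing with an equivariant self map of $\Sph$ of degree $[\Sigma_w:G]$. Since $M$ is $p$-local, it is an equivalence. So we may replace $\Sigma_w$ by $G$.

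The complex $[Z,F(K_{w,\bullet},M)_{hG}]$ is the reduced Bredon cochain complex of the $G$-space $K_w$, for the coefficient system
\[ G/H\mapsto[Z,F(G/H_+,M)_{hG}]. \]
It is obtained by mapping the complex of projective coefficient systems $G/H\mapsto\widetilde C_*(K_w^H)$ into this system. By Lemma~\ref{lem:fixed}, that complex is exact in degrees $\le s$. Being a nonnegatively graded complex of projectives, it is chain homotopy equivalent to one concentrated in degrees $>s$. The claim follows.
\end{proof}

\begin{thebibliography}{BHLS}
\bibitem[AHR]{AHR} M. Ando, M. J. Hopkins and C. Rezk, \emph{Multiplicative orientations of $KO$-theory and of the spectrum of topological modular forms}, preprint, 2010.
\bibitem[AC]{AC} G. Arone and M. Ching, \emph{Operads and chain rules for the calculus of functors}, Ast\'erisque 338 (2011).
\bibitem[ADL]{ADL} G. Arone, W. G. Dwyer and K. Lesh, \emph{Bredon homology of partition complexes}, Doc. Math. 21 (2016).
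\bibitem[AK]{AK} G. Arone and M. Kankaanrinta, \emph{A functorial model for iterated Snaith splitting with applications to calculus of functors}, Fields Inst. Commun. 19 (1998).
\bibitem[AM]{AM} G. Arone and M. Mahowald, \emph{The Goodwillie tower of the identity functor and the unstable periodic homotopy of spheres}, Invent. Math. 135 (1999).
\bibitem[BEM]{BEM} T. Bachmann, A. Engelmann and K. Mattis, \emph{Monadic resolutions for generalized spaces}, arXiv preprint, November 2025.
\bibitem[BHS]{BHS} S. Barkan, G. Heuts and Y. Shi, \emph{On periodic homotopy and homology equivalences of spaces}, arXiv:2604.10867.
\bibitem[BM]{BM} M. Basterra and M. A. Mandell, \emph{Homology and cohomology of $E_\infty$ ring spectra}, Math. Z. 249 (2005).
\bibitem[BR]{BR} M. Behrens and C. Rezk, \emph{The Bousfield--Kuhn functor and topological Andr\'e--Quillen cohomology}, Invent. Math. 220 (2020).
\bibitem[BCM]{BCM} M. Bendersky, E. B. Curtis and H. R. Miller, \emph{The unstable Adams spectral sequence for generalized homology}, Topology 17 (1978).
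\bibitem[BD]{BD} M. Bendersky and D. M. Davis, \emph{A stable approach to an unstable homotopy spectral sequence}, Topology 42 (2003).
\bibitem[BT]{BT} M. Bendersky and R. D. Thompson, \emph{The Bousfield--Kan spectral sequence for periodic homology theories}, Amer. J. Math. 122 (2000).
\bibitem[Bj\"o]{Bjo} A. Bj\"orner, \emph{Topological methods}, in Handbook of Combinatorics, Elsevier, 1995.
\bibitem[Bou82]{Bou82} A. K. Bousfield, \emph{$K$-localizations and $K$-equivalences of infinite loop spaces}, Proc. London Math. Soc. 44 (1982).
\bibitem[Bou94]{Bou94} A. K. Bousfield, \emph{Localization and periodicity in unstable homotopy theory}, J. Amer. Math. Soc. 7 (1994).
\bibitem[Bou01]{Bou01} A. K. Bousfield, \emph{On the telescopic homotopy theory of spaces}, Trans. Amer. Math. Soc. 353 (2001).
\bibitem[Bou03]{Bou03} A. K. Bousfield, \emph{Cosimplicial resolutions and homotopy spectral sequences in model categories}, Geom. Topol. 7 (2003).
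\bibitem[BK]{BK} A. K. Bousfield and D. M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.
\bibitem[BHLS]{BHLS} R. Burklund, J. Hahn, I. Levy and T. M. Schlank, \emph{$K$-theoretic counterexamples to Ravenel's telescope conjecture}, arXiv:2310.17459.
\bibitem[Far]{Far} E. Dror Farjoun, \emph{Cellular spaces, null spaces and homotopy localization}, Lecture Notes in Math. 1622, Springer, 1996.
\bibitem[Heu]{Heu} G. Heuts, \emph{Lie algebras and $v_n$-periodic spaces}, Ann. of Math. 193 (2021).
\bibitem[HSa]{HSa} M. Hovey and H. Sadofsky, \emph{Invertible spectra in the $E(n)$-local stable homotopy category}, J. London Math. Soc. 60 (1999).
\bibitem[HSt]{HSt} M. Hovey and N. Strickland, \emph{Comodules and Landweber exact homology theories}, Adv. Math. 192 (2005).
\bibitem[Kuh06]{Kuh06} N. J. Kuhn, \emph{Localization of Andr\'e--Quillen--Goodwillie towers, and the periodic homology of infinite loopspaces}, Adv. Math. 201 (2006).
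\bibitem[Kuh08]{Kuh08} N. J. Kuhn, \emph{A guide to telescopic functors}, Homology Homotopy Appl. 10 (2008).
\bibitem[MT]{MT} M. Mahowald and R. D. Thompson, \emph{The $K$-theory localization of an unstable sphere}, Topology 31 (1992).
\bibitem[Nau]{Nau} N. Naumann, \emph{The stack of formal groups in stable homotopy theory}, Adv. Math. 215 (2007).
\bibitem[Rav]{Rav} D. C. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Studies 128, Princeton, 1992.
\bibitem[RW]{RW} D. C. Ravenel and W. S. Wilson, \emph{The Morava $K$-theories of Eilenberg--MacLane spaces and the Conner--Floyd conjecture}, Amer. J. Math. 102 (1980).
\bibitem[Tho]{Tho} R. D. Thompson, \emph{An unstable change of rings for Morava $E$-theory}, arXiv preprint.
\end{thebibliography}

\end{document}
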